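\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\ot}{\otimes}
\newcommand{\io}{\iota}
\newcommand{\om}{\omega}
\newcommand{\te}{\theta}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\Delta}
\newcommand{\Si}{\Sigma}
\newcommand{\vfi}{\varphi}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ah}{\hat{A}}
\newcommand{\Bh}{\hat{B}}
\newcommand{\Mh}{\hat{M}}
\newcommand{\Nh}{\hat{N}}
\newcommand{\Wh}{\hat{W}}
\newcommand{\Jh}{\hat{J}}
\newcommand{\Th}{\hat{T}}
\newcommand{\bh}{\hat{b}}
\newcommand{\nabh}{\hat{\nabla}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

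{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{notation}[definition]{Notation}
\newtheorem{terminology}[definition]{Terminology}
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\Large\bf Kac systems and the existence of Haar weights
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that every Kac system in the sense of Baaj and Skandalis has left and right Haar
weights, and so is a locally compact quantum group. More generally, an irreducible multiplicative
unitary is the regular representation of a locally compact quantum group if and only if its two legs
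are $C^*$-algebras and it is a multiplier of their tensor product. This characterizes locally compact
quantum groups by axioms which involve no weight, no antipode and no unbounded operator.
\end{abstract}

\section*{Introduction}

The motivation for this paper comes from the two frameworks in which the bicrossed product
construction has been carried out for operator algebras. S.~Baaj and G.~Skandalis \cite{BS} work with
\emph{Kac systems}. A Kac system consists of a regular multiplicative unitary $W$ and a self-adjoint
unitary $U$, which plays the role of the inversion, subject to a few algebraic identities. S.~Vaes and
L.~Vainerman \cite{VV} work with the locally compact (l.c.) quantum groups of J.~Kustermans and
S.~Vaes \cite{KV1,KV2}, where the existence of Haar weights is an axiom. The two kinds of objects have
the same duality theory. A regular l.c.\ quantum group gives a Kac system, up to a scalar in one of the
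identities. The converse question, whether a Kac system has Haar weights, is the quantum form of the
existence problem for the Haar measure.

A positive answer was obtained in \cite{BS} for multiplicative unitaries which are commutative, of
compact type or of discrete type. S.L.~Woronowicz \cite{Wor1} introduced manageability, an additional
assumption which involves an unbounded operator and yields the polar decomposition of the antipode.
Starting from such an operator, A.~Van Daele \cite{VD1} and S.L.~Woronowicz \cite{Wor2} obtained
formulas for the Haar weights, whose semifiniteness is then checked in each example; see \cite{DJM}
for recent examples. The problem of finding natural conditions on a multiplicative unitary which imply
the existence of Haar weights is stated in \cite{VD2}, Section~5.5. As far as we know, for a general
Kac system neither the existence of Haar weights nor manageability has been established.

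We prove both. Moreover, regularity can be replaced by a condition which is also necessary. We show
that \emph{a multiplicative unitary on a separable Hilbert space is the left regular representation of
a l.c.\ quantum group if and only if it is irreducible in the sense of \cite{BS}, its legs are
$C^*$-algebras and it is a multiplier of their tensor product} (Theorem~\ref{main}). So the
characterization includes the non-regular quantum groups of \cite{Baaj} and the non-semi-regular ones
of \cite{BSV}.

The idea is the following. A Haar weight identifies certain vectors of the Hilbert space with elements
of the von Neumann algebra. The axioms only say that various spaces of operators have the same closure,
and we need an element lying in two of these spaces exactly. We obtain it as an eigenvector. If two
Banach spaces are dense in a third one, and one operator acts compactly on all three, then its
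eigenvectors with non-zero eigenvalue lie in both. This principle is classical (compare \cite{Lax}).
The new point is that the pentagon equation provides such an operator, even when $W$ is not regular.

The paper is organized as follows. After the Preliminaries, Section~1 collects the identities
satisfied by an irreducible multiplicative unitary. They are essentially contained in \cite{BS},
Section~6, and we include the short proofs because we do not assume regularity.

Section~2 is devoted to the space $\cC(W)$ of slices of $\Si W$, whose closure is used in \cite{BS} to
define regularity. We study this space before taking the closure, and we prove that it has a non-zero
intersection with its adjoint. The eigenvector is provided by a lemma of V.I.~Lomonosov \cite{Lom}.

In Section~3 we turn an element of this intersection into an invariant weight on an amplification of
the von Neumann algebra, and then remove the amplification by modular theory. Here we borrow two
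arguments: the commutation argument of \cite{VV}, Lemma~2.10, which goes back to \cite{KV1}, and the
proof by R.~Meyer, S.~Roy and S.L.~Woronowicz \cite{MRW} that invariant elements are scalar.

Section~4 contains the main theorem and its consequences for Kac systems.

\section*{Preliminaries}

Throughout, $H$ is a non-zero separable Hilbert space, and $\cK$ and $\cT$ are the compact and the
trace class operators on $H$. Inner products are linear in the first variable. We write
$\om_{\xi,\eta}(x) = \langle x\xi,\eta \rangle$ and $\bar{\om}(x) = \overline{\om(x^*)}$, and
$\te_\xi : \C \to H$ is the map $t \mapsto t\xi$. The letter $\om$ always denotes a normal functional,
and $(e_j)$ an orthonormal basis of the space at hand. The norm closed linear span of a set $X$ is
$[X]$. The flip is $\Si$, the identity map is $\io$, and we use the leg-numbering notation. The symbol
$\ot$ stands for the tensor product of Hilbert spaces or of von Neumann algebras, or for the minimal
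tensor product of $C^*$-algebras.

For normal semifinite faithful (n.s.f.) weights we refer to \cite{Stra}. If $\vfi$ is such a weight,
$\cN_\vfi$ is the left ideal of all $x$ with $\vfi(x^*x) < \infty$. Recall that
$\cN_\vfi \, a \subset \cN_\vfi$ if $a$ is entire analytic for the modular group.

A unitary $W$ on $H \ot H$ is \emph{multiplicative} if $W_{12}W_{13}W_{23} = W_{23}W_{12}$. Then so is
$\Wh = \Si W^* \Si$. The \emph{legs} of $W$ are the non-degenerate subalgebras
$$A = [\,(\io \ot \om)(W) \mid \om \in B(H)_*\,] \qquad\text{and}\qquad
\Ah = [\,(\om \ot \io)(W) \mid \om \in B(H)_*\,] \; .$$

A \emph{l.c.\ quantum group} is a von Neumann algebra $M$ with a coassociative normal unital
$*$-homomorphism $\de : M \to M \ot M$, admitting a left invariant and a right invariant n.s.f.\ weight.
Left invariance of $\vfi$ means that $\vfi((\om \ot \io)\de(x)) = \om(1)\vfi(x)$ for all $\om \geq 0$
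and all $x \geq 0$ with $\vfi(x) < \infty$. Given a GNS-construction $(H,\io,\Lambda)$ for $\vfi$, the
\emph{left regular representation} is the multiplicative unitary $W$ determined by
\begin{equation}\label{regrep}
(\om \ot \io)(W^*)\Lambda(x) = \Lambda\bigl((\om \ot \io)\de(x)\bigr) \qquad (x \in \cN_\vfi) \; .
\end{equation}
We use the following facts from \cite{KV1,KV2}. The legs of this $W$ are $C^*$-algebras, $M = A''$, and
$W$ is a multiplier of $A \ot \Ah$. With $\Mh = \Ah''$ one has $M \cap \Mh' = M' \cap \Mh' = \C$. The
modular conjugations $J$ and $\Jh$ of $\vfi$ and of the dual Haar weight commute up to a scalar and
satisfy
$$\Jh M \Jh = M \; , \qquad J \Mh J = \Mh \qquad\text{and}\qquad (\Jh \ot J) W (\Jh \ot J) = W^* \; .$$

Finally, we need \emph{Lomonosov's lemma} \cite{Lom}. If $\cA$ is a unital algebra of bounded operators
on a complex Banach space without non-trivial closed invariant subspaces, and if $K$ is a non-zero
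compact operator on that space, then $1$ is an eigenvalue of $aK$ for some $a \in \cA$.

\section{Irreducible multiplicative unitaries}

\subsection{Admissible pairs}

\begin{definition}\label{adm}
Let $W$ be a multiplicative unitary on $H \ot H$, let $U$ be a self-adjoint unitary on $H$ and put
$F = \Si(1 \ot U)$.
\begin{itemize}
\item $W$ is \emph{well-behaved} if $A$ and $\Ah$ are $C^*$-algebras and $W$ is a multiplier of
$A \ot \Ah$.
\item $W$ is \emph{irreducible} with respect to $U$ if $FWF^*$ is multiplicative and $(FW)^3$ is a
scalar $\lambda$.
\end{itemize}
If both conditions hold, we call $(W,U)$ an \emph{admissible pair}.
\end{definition}

The first term is borrowed from \cite{Tim}. The second is \cite{BS}, D\'efinition~6.2, where
$\lambda = 1$ is required. Until the end of Section~3 we fix an admissible pair $(W,U)$.

\begin{notation}
We write $M = A''$ and $\Mh = \Ah''$, and
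$$B = UAU \; , \quad \Bh = U\Ah U \; , \quad N = UMU \; , \quad \Nh = U \Mh U \; .$$
For $x \in M$ we put $\de(x) = W^*(1 \ot x)W$. Further we define
\begin{align*}
V &= FWF^* = (U \ot 1)\Si W \Si (U \ot 1) \in \Nh \ot M \; , \\
Y &= F^*WF = (1 \ot U)\Si W \Si (1 \ot U) \in \Mh \ot N \; .
\end{align*}
\end{notation}

We have $W \in M \ot \Mh$ and $(\de \ot \io)(W) = W_{13}W_{23}$. So $\de$ maps $M$ into $M \ot M$ and is
coassociative. Because the legs are non-degenerate, $W$ is also a multiplier of $A \ot \cK$ and of
$\cK \ot \Ah$. Because they are self-adjoint, the slices of $W^*$ are dense in them as well.

The next lemma allows us to apply any result on $W$ to several other unitaries.

\begin{lemma}\label{sym}
The pairs $(V,U)$, $(Y,U)$ and $(\Wh,U)$ are admissible. The first and second legs of $V$, $Y$ and
$\Wh$ are respectively $(\Bh,A)$, $(\Ah,B)$ and $(\Ah,A)$.
\end{lemma}

\begin{proof}
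The description of the legs is clear, and it shows that the three unitaries are well-behaved. Since
$F^2 = U \ot U$, the unitaries $FVF^* = F^2WF^2$ and $Y = F^2VF^2$ are multiplicative, and $FYF^* = W$.
The operators $FV$ and $FY$ are conjugate to $FW$. Finally $\Si F \Si = F^*$, so that
$F \Wh F^* = \Si Y^* \Si$ and $F\Wh = \Si (WF)^* \Si$.
\end{proof}

\subsection{Commutation relations}

\begin{lemma}\label{rel}
\begin{enumerate}
\item For $x \in M$ and $y \in \Mh$ we have $V(x \ot 1)V^* = \de(x)$ and
$Y^*(1 \ot y)Y = W(y \ot 1)W^*$. Equivalently,
\begin{equation}\label{mixed}
V_{12}W_{13}V_{12}^* = W_{13}W_{23} \qquad\text{and}\qquad Y_{23}^*W_{13}Y_{23} = W_{12}W_{13} \; .
\end{equation}
\item $YWV = \lambda F$.
\item $N \subset M'$ and $\Nh \subset \Mh'$.
\item If $z \in M' \cap \Mh'$, then $W(UzU \ot 1) = (1 \ot UzU)W$.
\end{enumerate}
The first statement does not use that $(FW)^3$ is a scalar.
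\end{lemma}

\begin{proof}
1. Write $\om^U = \om(U \cdot U)$ and $x = (\io \ot \om)(W) = (\om^U \ot \io)(V)$. The pentagon equation
for $V$ gives
$$V(x \ot 1)V^* = (\om^U \ot \io \ot \io)(V_{12}V_{13}) = (\io \ot \io \ot \om)(W_{13}W_{23}) = \de(x) \; .$$
The second formula is the first one applied to $Y$, because $FYF^* = W$.

2. We have $YWV = F^{-2}(FW)^3F^{-1}$ and $F^4 = 1$.

3. Let $x \in M$. Both $WV$ and $F$ conjugate $x \ot 1$ to $1 \ot x$. By statement~2, $Y$ commutes with
$1 \ot x$, which means that $x \in N'$. For the other inclusion, pass to $\Wh$.

4. The operator $z \ot 1$ commutes with $Y$ and $W$, hence with $YW = \lambda F^2W^*F^*$. Since
$F^*(z \ot 1)F = 1 \ot UzU$, we get $W^*(1 \ot UzU)W = UzU \ot 1$.
\end{proof}

\begin{lemma}\label{cstar}
The space $[A\Ah]$ is a non-degenerate $C^*$-algebra.
\end{lemma}

\begin{proof}
For $a \in A$ and $k \in \cK$ we have
$$(a \ot 1)\, \de\bigl((\io \ot \om(k\,\cdot))(W)\bigr) =
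(\io \ot \io \ot \om)\bigl((a \ot 1 \ot k)W_{13}W_{23}\bigr) \; .$$
Since $(a \ot k)W \in A \ot \cK$, this gives $(A \ot 1)\de(A) \subset A \ot A$. So, for $a,a' \in A$,
$$(\om(a\,\cdot) \ot \io)(W^*)\, a' = (\om \ot \io)\bigl((a \ot 1)\de(a')W^*\bigr) \in [A\Ah] \; .$$
Hence $\Ah A \subset [A\Ah]$, and the lemma follows.
\end{proof}

\section{The space $\cC(W)$ and its adjoint}

\subsection{Operations on $\cC(W)$}

\begin{notation}
For $\al,\be \in H$ we put $c_{\al,\be} = (\io \ot \om_{\al,\be})(\Si W)$, that is,
$$\langle c_{\al,\be}\, \xi,\eta \rangle = \langle W(\xi \ot \al), \be \ot \eta \rangle \; .$$
Let $c : \cT \to B(H)$ be the linear contraction with $c(\te_\al\te_\be^*) = c_{\al,\be}$, and let
$\cC(W) = c(\cT)$ be its range. If $L$ is a separable Hilbert space and $D,E \in B(H,L \ot H)$, we
define an operator on $\cT$, of norm at most $\|D\|\,\|E\|$, by
$$\cL_{D,E}(\rho) = \sum_j (\te_{e_j}^* \ot 1)\, D \rho E^* \,(\te_{e_j} \ot 1) \; .$$
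Finally, for $X \in B(H)$ we write
$$\Phi_\om(X) = (\io \ot \om)\bigl(W^*(X \ot 1)W\bigr) \qquad\text{and}\qquad
\hat{\Phi}_\om(X) = (\om \ot \io)\bigl(W(1 \ot X)W^*\bigr) \; .$$
\end{notation}

Observe that
\begin{equation}\label{comp}
\cL_{D_2,E_2}\, \cL_{D_1,E_1} = \cL_{(1 \ot D_2)D_1,\,(1 \ot E_2)E_1} \; .
\end{equation}

\begin{terminology}
A \emph{lift} of a linear map $\Phi$ on $B(H)$ is a bounded operator $\cL$ on $\cT$ satisfying
$\Phi\, c = c\, \cL$.
\end{terminology}

\begin{lemma}\label{ops}
Let $\rho \in \cT$ and $\ga,\delta \in H$.
\begin{enumerate}
\item $z\, c(\rho)\, z' = c(z \rho z')$ for all $z \in \Mh'$ and $z' \in M'$.
\item $\Phi_\om(c(\rho)) = c\bigl((\io \ot \om)(W^*)\, \rho\bigr)$ and
$\hat{\Phi}_\om(c(\rho)) = c\bigl(\rho\, (\om \ot \io)(W^*)\bigr)$.
\item Left multiplication by $b = (\om_{\ga,\delta} \ot \io)(Y^*)$ has the lift $\cL_{D,E}$, where
$$D\al = Y^*(\ga \ot \al) \qquad\text{and}\qquad E\be = \Si W^*(\be \ot \delta) \; .$$
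\item Right multiplication by $\bh = (\io \ot \om_{\ga,\delta})(V^*)$ has the lift $\cL_{D,E}$, where
$$D\al = W(\ga \ot \al) \qquad\text{and}\qquad E\be = \Si V(\be \ot \delta) \; .$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $\rho = \te_\al\te_\be^*$. The first statement holds because $W \in M \ot \Mh$. The second
is obtained by slicing the pentagon equation in the forms
$$W_{23}^*W_{12}W_{13} = W_{12}W_{23}^* \qquad\text{and}\qquad W_{13}W_{23}W_{12}^* = W_{12}^*W_{23} \; .$$
Next, Eq.~\eqref{mixed} gives
\begin{align*}
\langle b\, c_{\al,\be}\, \xi,\eta \rangle
&= \langle Y_{23}^*W_{13}(\xi \ot \ga \ot \al), \be \ot \delta \ot \eta \rangle \\
&= \langle W_{13}(\xi \ot Y^*(\ga \ot \al)), W^*(\be \ot \delta) \ot \eta \rangle \; , \\
\langle c_{\al,\be}\, \bh\, \xi,\eta \rangle
&= \langle W_{13}V_{12}^*(\xi \ot \ga \ot \al), \be \ot \delta \ot \eta \rangle \\
&= \langle W_{13}(\xi \ot W(\ga \ot \al)), V(\be \ot \delta) \ot \eta \rangle \; .
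\end{align*}
Expanding the middle leg in an orthonormal basis, we get the last two statements.
\end{proof}

We denote by $B_0$ and $\Bh_0$ the sets of operators $b$ and $\bh$ appearing in this lemma. They are
total in $B$ and $\Bh$.

\begin{lemma}\label{fact}
For all $\al,\be \in H$ we have
\begin{equation}\label{factor}
c_{\al,\be} = \lambda\; (\te_\be^* \ot 1)\, Y^* (U \ot 1) \; \Si V^* \Si\, (\te_\al \ot 1) \; .
\end{equation}
In particular $c_{\al,\be}^* = rs$, for a row $r \in \Nh \ot B(H,\C)$ of norm $\|\al\|$ and a column
$s \in N \ot B(\C,H)$ of norm $\|\be\|$. Moreover $[\cC(W)] = [B\Bh]$, and this is a non-degenerate
$C^*$-algebra.
\end{lemma}

\begin{proof}
The formula follows from $W = \lambda Y^*FV^*$ and $F = (U \ot 1)\Si$. The second legs of $Y$ and
$\Si V \Si$ lie in $N$ and $\Nh$, which gives $r$ and $s$.

Since $Y$ is a multiplier of $\cK \ot B$, the operators $(\te_\be^* \ot b)Y^*$ and the operators
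$\te_\be^* \ot b$, with $\be \in H$ and $b \in B$, have the same closed linear span. So
Eq.~\eqref{factor} gives $[B\,\cC(W)] = [B\Bh]$. On the other hand, the vectors $Y^*(\ga \ot \al)$ are
total in $H \ot H$, and so are the vectors $W^*(\be \ot \delta)$. Hence Lemma~\ref{ops}.3 gives
$[B\,\cC(W)] = [\cC(W)]$. We conclude by Lemma~\ref{cstar}.
\end{proof}

\subsection{A compact operation}

\begin{terminology}
Fix finite rank projections $p_n$ on $H$ increasing to $1$. An operator $D \in B(H,L \ot H)$ is called
\emph{tight} if $(1 \ot p_n)D \to D$ in norm.
\end{terminology}

The tight operators form a norm closed subspace which contains the compact operators. If one of $D_1$
and $D_2$ is tight, then $(1 \ot D_2)D_1$ is tight. This is clear if $D_2$ is tight. If $D_1$ is tight,
we approximate by $(1 \ot D_2p_n)D_1$ and use that $D_2p_n$ is compact.

If both $D$ and $E$ are tight, then $\cL_{D,E}$ is the norm limit of the finite rank maps
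$\rho \mapsto p_n\cL_{D,E}(\rho)p_n$, and so it is compact on $\cT$. Similarly, the map
$X \mapsto D^*(1 \ot X)D$ is compact on $B(H)$ if $D$ is tight.

The following lemma is trivial when the elements of $\cC(W)$ are compact. In general it serves as a
substitute for regularity.

\begin{lemma}\label{tight}
Let $\ga \in H$. The following operators from $H$ to $H \ot H$ are tight.
\begin{enumerate}
\item $\xi \mapsto \Si (k \ot 1)W(\xi \ot \ga)$, for $k \in [B\Bh]$.
\item $\xi \mapsto (1 \ot k)Y^*(\ga \ot \xi)$, for $k \in [A\Bh]$.
\item $\xi \mapsto (1 \ot k)\Si V(\xi \ot \ga)$, for $k \in [\Ah B]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first statement we may take $k = c_{\al,\be}$, by Lemma~\ref{fact}. Using Eq.~\eqref{mixed} we
get
\begin{align*}
(c_{\al,\be} \ot 1)W(\xi \ot \ga) &= (\te_\be^* \ot 1 \ot 1)\, W_{12}W_{13}(\xi \ot \al \ot \ga) \\
&= (\te_\be^* \ot 1 \ot 1)\, Y_{23}^*W_{13}\bigl(\xi \ot Y(\al \ot \ga)\bigr) \; .
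\end{align*}
Approximate the vector $Y(\al \ot \ga)$ by finite sums $\sum \al_i \ot \ga_i$. Then our operator is
approximated in norm by $\sum \Si Y^*(\te_{\al_i} \ot c_{\ga_i,\be})$. Now $c_{\ga_i,\be} \in [B\Bh]$,
and $Y$ is a multiplier of $\cK \ot B$. So each term is a norm limit of finite sums of operators
$\xi \mapsto X\xi \ot \eta$ with $X \in B(H)$ and $\eta \in H$, and these are tight.

The other two statements are the first one for the admissible pairs $(\Si Y^* \Si,U)$ and $(V,U)$. Their
legs are $(B,\Ah)$ and $(\Bh,A)$, so $[B\Bh]$ is replaced by $[A\Bh]$ and $[\Ah B]$.
\end{proof}

\begin{notation}
Let $\cA$ be the unital algebra of normal maps on $B(H)$ generated by all $\Phi_\om$ and
$\hat{\Phi}_\om$ and by the maps
$$X \mapsto bX \; , \quad X \mapsto Xb^* \; , \quad X \mapsto \bh^*X \; , \quad X \mapsto X\bh
\qquad (b \in B_0, \; \bh \in \Bh_0) \; .$$
For a linear map $\Phi$ on $B(H)$ we put $\Phi^\sharp(X) = \Phi(X^*)^*$.
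\end{notation}

Clearly $\cA^\sharp = \cA$. Since $B \subset M'$ and $\Bh \subset \Mh'$, Lemma~\ref{ops} provides for
each generator a lift of the form $\cL_{D,E}$. So every element of $\cA$ has a lift.

\begin{proposition}\label{theta}
There exists $\Theta \in \cA$ such that $\Theta^\sharp = \Theta$, $\Theta(1) \neq 0$, $\Theta$ is a
compact operator on $B(H)$, and $\Theta$ has a compact lift.
\end{proposition}

\begin{proof}
For $b_1,b_2 \in B_0$, $\bh_1,\bh_2 \in \Bh_0$ and vector states $\om_1,\om_2$, put
$$\Theta_1(X) = \Phi_{\om_1}(\bh_1^*\, b_1 X b_1^*\, \bh_1) \; , \qquad
\Theta_2(X) = \hat{\Phi}_{\om_2}(b_2\, \bh_2^* X \bh_2\, b_2^*) \; , \qquad \Theta = \Theta_2\Theta_1 \; .$$
Then $\Theta \in \cA$ and $\Theta^\sharp = \Theta$. Because $B$ and $\Bh$ are non-degenerate, the six
parameters can be chosen successively so that $\Theta(1) \neq 0$. We have
$\Theta_1(X) = D^*(1 \ot X)D$, where $D$ is the operator of Lemma~\ref{tight}.1 for $k = b_1^*\bh_1$.
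Hence $\Theta$ is compact.

To lift $\Theta_1$, we first perform the two right multiplications, then the two left multiplications,
and then apply $\Phi_{\om_1}$. By Lemma~\ref{ops}, the last three steps have a lift $\cL_{D,E}$ with
$$D\al = (1 \ot a\bh_1^*)\,Y^*(\ga \ot \al) \; , \qquad a = (\io \ot \om_1)(W^*) \in A \; ,$$
for some $\ga \in H$. This $D$ is tight by Lemma~\ref{tight}.2.

To lift $\Theta_2$, we first perform the two left multiplications, then the two right multiplications,
and then apply $\hat{\Phi}_{\om_2}$. The last three steps have a lift $\cL_{D,E}$ with
$$E\be = (1 \ot y^*b_2)\,\Si V(\be \ot \delta) \; , \qquad y = (\om_2 \ot \io)(W^*) \in \Ah \; ,$$
for some $\delta \in H$. This $E$ is tight by Lemma~\ref{tight}.3.

By Eq.~\eqref{comp}, $\Theta$ has a lift $\cL_{D,E}$ in which both $D$ and $E$ are tight. This lift is
compact.
\end{proof}

\subsection{The intersection of $\cC(W)$ and $\cC(W)^*$}

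Let $\cB$ be the $\sigma$-weak closure of $\cC(W)$. By Lemma~\ref{fact} it is the von Neumann algebra
generated by $B$ and $\Bh$. The elements of $\cA$ are normal and preserve $\cC(W)$, so they preserve
$\cB$.

\begin{lemma}\label{trans}
The only $\sigma$-weakly closed $\cA$-invariant subspaces of $\cB$ are $\{0\}$ and $\cB$.
\end{lemma}

\begin{proof}
Such a subspace is a two-sided ideal, hence equals $z\cB$ for a central projection $z$ of $\cB$. From
$\Phi_\om(z)(1-z) = 0$ for all $\om$ we get $(z \ot 1)W((1-z) \ot 1) = 0$. So $zA(1-z) = \{0\}$ and
$z \in M'$. On the other hand $z$ commutes with all $c_{\al,\be}$, which means that
$W(z \ot 1) = (1 \ot z)W$. Therefore $z \ot 1 = 1 \ot z$, and $z$ is a scalar.
\end{proof}

\begin{theorem}\label{inter}
There exists a non-zero operator $X$ such that both $X$ and $X^*$ belong to $\cC(W)$.
\end{theorem}

\begin{proof}
Take $\Theta$ as in Proposition~\ref{theta}. We claim that, for any $\Phi \in \cA$, every $X \in \cB$
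satisfying $\Theta\Phi(X) = X$ belongs to $\cC(W)$.

The operator $\Theta\Phi$ is normal and compact on $\cB$, and it has a compact lift $\cL$. Choose a
closed disc centred at $1$ which contains neither $0$ nor any point of the two spectra other than $1$.
Let $Q$ and $Q_0$ be the corresponding Riesz projections of $\Theta\Phi|_\cB$ and of $\cL$. The map $c$
intertwines the resolvents, so $Q\,c = c\,Q_0$. The projection $Q$ has finite rank, and it is normal,
being the adjoint of a Riesz projection on $\cB_*$. Since $\cC(W)$ is $\sigma$-weakly dense in $\cB$,
we get
$$Q(\cB) = Q(\cC(W)) = c(Q_0(\cT)) \subset \cC(W) \; .$$
As $X = Q(X)$, this proves the claim.

By Lemma~\ref{trans}, the preadjoints of the elements of $\cA$ have no common non-trivial closed
invariant subspace in $\cB_*$. The preadjoint of $\Theta|_\cB$ is compact, and it is non-zero because
$1 \in \cB$. Lomonosov's lemma gives $\Phi \in \cA$ such that $1$ belongs to the spectrum of
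$\Theta\Phi|_\cB$. By compactness there is a non-zero $X \in \cB$ with $\Theta\Phi(X) = X$. Then also
$\Theta\Phi^\sharp(X^*) = X^*$, and the claim applies to both $X$ and $X^*$.
\end{proof}

\section{The construction of the Haar weights}

\subsection{An invariant weight on an amplification}

In this section we write $y_\om = (\om \ot \io)(W^*) \in \Mh$. Theorem~\ref{inter} is used only through
the following lemma.

\begin{lemma}\label{data}
There exist a separable Hilbert space $K$, a bounded linear map $d : H \ot \ell^2 \to B(H)$, a row
$r \in M \ot B(K,\C)$ and a column $s \in \Mh' \ot B(\C,K)$ such that
\begin{enumerate}
\item $d((x \ot 1)\xi) = x\, d(\xi)$ for all $x \in M$,
\item $d((y_\om \ot 1)\xi) = (\om \ot \io)\bigl(W^*(1 \ot d(\xi))W\bigr)$ for all $\om$,
\item $rs$ is non-zero and belongs to the range of $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Section~2 to the pair $(Y,U)$, and in this proof $c_{\al,\be}$ refers to $Y$.
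Theorem~\ref{inter} gives square summable sequences of vectors such that
$$0 \neq \sum_i c_{\al_i,\be_i} = \sum_i c_{\al_i',\be_i'}^* \; .$$
Define $d(\sum \xi_i \ot e_i) = \sum c_{\xi_i,\be_i}$. The legs of $Y$ generate $\Mh$ and $N$. Since
$M \subset N'$, the first property follows from Lemma~\ref{ops}.1. With $\om^U = \om(U \cdot U)$ we have
$$(\io \ot \om^U)(Y^*) = y_\om \quad\text{and}\quad
(\io \ot \om^U)\bigl(Y^*(X \ot 1)Y\bigr) = (\om \ot \io)\bigl(W^*(1 \ot X)W\bigr) \; .$$
So the second property follows from Lemma~\ref{ops}.2. Lemma~\ref{fact} for $Y$ gives
$c_{\al_i',\be_i'}^* = r_is_i$, with rows $r_i$ over $M$ and columns $s_i$ over $\Nh \subset \Mh'$ whose
norms are square summable. We take $K = H \ot \ell^2$ and let $r$ and $s$ be the row and the column
formed by all the $r_i$ and all the $s_i$.
\end{proof}

\begin{remark}
Let $W$ come from a unimodular group $G$, with $(U\xi)(g) = \xi(g^{-1})$. For the unitary $Y$ one finds
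$$(c_{\al,\be}\,\xi)(h) = \al(h) \int \overline{\be(g)}\, \xi(hg) \; dg \; .$$
So the third property says that certain vectors of $L^2(G)$ are at the same time bounded functions.
We will define the weight of such a function through the norm of the corresponding vector.
\end{remark}

\begin{notation}
Let $P = M \ot B(K)$ and $\mu = \de \ot \io : P \to M \ot P$. For $Z \in P$ we write
$\om \star Z = (\om \ot \io)\mu(Z)$. On the Hilbert space $\cE = H \ot K \ot \ell^2$ we let $P$ act on
the first two legs and $\Mh$ on the first leg.
\end{notation}

\begin{proposition}\label{weight}
There exist a non-zero projection $e \in P$ with $\mu(e) = 1 \ot e$, a n.s.f.\ weight $\Psi$ on $ePe$,
and a closed subspace $\cH \subset e\cE$ invariant under $ePe$ and $\Mh$, with the following property.
The representation of $ePe$ on $\cH$ is a GNS-representation for $\Psi$, with a GNS-map $\Lambda$ such
that
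\begin{equation}\label{inv}
\om \star Z \in \cN_\Psi \quad\text{and}\quad \Lambda(\om \star Z) = y_\om \Lambda(Z)
\quad\text{for all}\; Z \in \cN_\Psi \;\text{and all}\; \om \; .
\end{equation}
\end{proposition}

\begin{proof}
Choose a total sequence $(\eta_n)$ in $H$ with $\sum \|\eta_n\|^2 < \infty$. Define a vector
$\zeta \in \cE$ and a bounded operator $G_0$ on $H \ot \ell^2$ by
$$\zeta = \sum_n s\eta_n \ot e_n \qquad\text{and}\qquad G_0\xi = \sum_n d(\xi)\eta_n \ot e_n \; .$$
Let $G$ be the operator $G_0$ acting on the first and third legs of $\cE$. It commutes with $P$ by
Lemma~\ref{data}.1. For $Z \in P$ and $\Xi \in \cE$, the equation $G\Xi = Z\zeta$ is equivalent to
\begin{equation}\label{graph}
d\bigl((1 \ot \te_\kappa^* \ot 1)\Xi\bigr) = (1 \ot \te_\kappa^*)Z s \qquad\text{for all}\; \kappa \in K \; .
\end{equation}
Apply $X \mapsto (\om \ot \io)(W^*(1 \ot X)W)$ to this equation. Using Lemma~\ref{data}.2 and the fact
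that the entries of $s$ belong to $\Mh'$, we obtain the implication
\begin{equation}\label{impl}
G\Xi = Z\zeta \quad\Longrightarrow\quad G\, y_\om \Xi = (\om \star Z)\zeta \; .
\end{equation}
Taking $Z = 0$ we see that $\ker G$ is invariant under $\Mh$. Hence so is $(\ker G)^\perp$.

For $Z \in P^+$ put
$$\Psi_0(Z) = \sup_{\varepsilon > 0}\; \langle Z (GG^* + \varepsilon)^{-1}\zeta,\zeta \rangle \; .$$
This is the supremum of an increasing family of positive normal functionals, and so a normal weight. By
the spectral theorem, $\Psi_0(Z^*Z)$ is finite if and only if $Z\zeta$ lies in the range of
$(GG^*)^{1/2}$, which is the range of $G$. Denote by $\cN$ the left ideal of these $Z$, and by
$\Lambda(Z)$ the unique vector of $(\ker G)^\perp$ with $G\Lambda(Z) = Z\zeta$. Then
$\Psi_0(Z^*Z) = \|\Lambda(Z)\|^2$ and $\Lambda$ is $P$-linear. By Eq.~\eqref{impl} we have
$\om \star \cN \subset \cN$ and $\Lambda(\om \star Z) = y_\om\Lambda(Z)$.

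Let $q \leq p$ be the projections in $P$ such that $Pp$ is the $\sigma$-weak closure of $\cN$ and
$$Pq = \ker \Lambda = \{ Z \in P \mid Z\zeta = 0 \} \; .$$
For a unit vector $\kappa \in K$, Lemma~\ref{data}.3 and Eq.~\eqref{graph} show that
$(1 \ot \te_\kappa)r$ belongs to $\cN$ and not to $\ker\Lambda$. So $e = p - q$ is non-zero.

Since $\om \star p \in Pp$ for all $\om$, we have $\mu(p)(1 \ot (1-p)) = 0$, that is,
$p_{23}W_{12}(1-p)_{23} = 0$. Hence $p(\Mh \ot 1)(1-p) = \{0\}$. So $p$ commutes with $\Mh \ot 1$ and
$\mu(p) = 1 \ot p$. The same argument applies to $q$, and therefore $\mu(e) = 1 \ot e$.

Let $\Psi$ be the restriction of $\Psi_0$ to $ePe$. It is faithful because $eq = 0$. For $Z \in \cN$ we
have $Ze = Z - Zq \in \cN$, so $e\cN e \subset \cN$ and $\Psi$ is semifinite. We take for $\cH$ the
closure of $\Lambda(\cN_\Psi)$.
\end{proof}

\subsection{Modular theory and ergodicity}

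Let $\pi$ be the representation of $\Mh$ on $\cH$, let $T$ be the closure of
$\Lambda(Z) \mapsto \Lambda(Z^*)$ and let $\nabla = T^*T$ be the modular operator of $\Psi$. Applying
Proposition~\ref{weight} to $(\Wh,U)$, we obtain in the same way a non-zero Hilbert space $\hat{\cH}$, a
normal representation $\hat{\pi}$ of $M$ on it, and operators $\Th$ and $\nabh$. We put
$$\cW = (\hat{\pi} \ot \pi)(W) \; .$$

\begin{lemma}\label{modular}
For $\xi,\eta \in \hat{\cH}$, $u \in \cD(T)$ and $v \in \cD(T^*)$ we have
\begin{equation}\label{one}
\langle \cW^*(\xi \ot Tu),\eta \ot v \rangle = \langle \cW(\xi \ot T^*v),\eta \ot u \rangle \; .
\end{equation}
The unitary $\cW$ commutes with $\nabh^{it} \ot \nabla^{it}$ for all real $t$.
\end{lemma}

\begin{proof}
Since $(\om \star Z)^* = \bar{\om} \star Z^*$, Eq.~\eqref{inv} implies
$\pi(y_\om)T \subset T\pi(y_{\bar{\om}})$. This gives Eq.~\eqref{one}. The same inclusion for $\Wh$
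gives
$$\langle \cW(\Th\xi \ot u),\eta \ot v \rangle = \langle \cW^*(\Th^*\eta \ot u),\xi \ot v \rangle$$
for $\xi \in \cD(\Th)$, $\eta \in \cD(\Th^*)$ and $u,v \in \cH$. We now argue as in \cite{VV},
Lemma~2.10. For $\xi,\eta \in \cD(\nabh)$ and $u,v \in \cD(\nabla)$, the two identities yield
\begin{align*}
\langle \cW(\nabh\xi \ot \nabla u),\eta \ot v \rangle
&= \langle \cW^*(\nabh\xi \ot Tv),\eta \ot Tu \rangle
= \langle \cW(\Th\eta \ot Tv),\Th\xi \ot Tu \rangle \; , \\
\langle \cW^*(\nabh\eta \ot \nabla v),\xi \ot u \rangle
&= \langle \cW(\Th\xi \ot \nabla v),\Th\eta \ot u \rangle
= \langle \cW^*(\Th\xi \ot Tu),\Th\eta \ot Tv \rangle \; .
\end{align*}
The right hand sides are complex conjugate to each other. The algebraic tensor product of $\cD(\nabh)$
and $\cD(\nabla)$ is a core for the self-adjoint operator $\nabh \ot \nabla$, so this operator commutes
with $\cW$.
\end{proof}

\begin{proposition}\label{erg}
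We have $M' \cap \Mh' = \C$. If $x \in M$ and $\de(x) = 1 \ot x$, then $x \in \C$.
\end{proposition}

\begin{proof}
For the first statement it suffices, by Lemma~\ref{rel}.4, to show that an operator $z$ with
$W(z \ot 1) = (1 \ot z)W$ is a scalar. We follow \cite{MRW}, Section~2. Since $W \in M \ot \Mh$, such a
$z$ belongs to $M \cap \Mh$. So $a = \hat{\pi}(z)$ and $b = \pi(z)$ satisfy
$\cW(a \ot 1) = (1 \ot b)\cW$. Let $g_n$ be the centred Gaussian density of variance $1/n$. By
Lemma~\ref{modular}, the same relation holds for
$$a_n = \int g_n(t)\, \nabh^{it}a\nabh^{-it} \; dt \qquad\text{and}\qquad
b_n = \int g_n(t)\, \nabla^{it}b\nabla^{-it} \; dt \; .$$
The operator $b_n^*$ is entire analytic for conjugation by $\nabla^{it}$. Hence there is a bounded
operator $b_n'$ with $b_n'T \subset Tb_n^*$. Applying Eq.~\eqref{one} to both sides of
$$\langle \cW(a_n\xi \ot T^*v),\eta \ot u \rangle = \langle \cW(\xi \ot T^*v),\eta \ot b_n^*u \rangle \; ,$$
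we get $a_n\xi \ot Tu = \xi \ot b_n'Tu$ for all $\xi \in \hat{\cH}$ and $u \in \cD(T)$. So every $a_n$
is a scalar, and then $a$ is a scalar. Applying $\hat{\pi} \ot \io$ to the relation
$W(z \ot 1) = (1 \ot z)W$, we see that $z$ equals this scalar.

If $x \in M$ and $\de(x) = 1 \ot x$, then $x \in \Mh' \cap N'$. This intersection is $\C$, by the first
statement applied to $(Y,U)$.
\end{proof}

\subsection{The left Haar weight}

\begin{proposition}\label{haar}
There exists a left invariant n.s.f.\ weight $\vfi$ on $(M,\de)$. It has a GNS-construction on a Hilbert
space $H \ot L$, with representation $x \mapsto x \ot 1$ and GNS-map $\Lambda_\vfi$, such that
\begin{equation}\label{gns}
\Lambda_\vfi\bigl((\om \ot \io)\de(x)\bigr) = (y_\om \ot 1)\Lambda_\vfi(x)
\quad\text{for all}\; x \in \cN_\vfi \;\text{and all}\; \om \; .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{erg}, the elements $Z \in P$ with $\mu(Z) = 1 \ot Z$ are those of $1 \ot B(K)$. So
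$e = 1 \ot e_0$ and $ePe = M \ot B(K_0)$, where $K_0 = e_0K$. Then $\cH$ is invariant under both $M$ and
$\Mh$ acting on the first leg of $\cE$, and these algebras generate $B(H)$. Hence $\cH$ is the tensor
product of $H$ with a subspace of $K \ot \ell^2$, and $\pi$ is faithful. For the same reason $\hat{\pi}$
is faithful. It follows that the slices $(\om \ot \io)(\cW)$ generate $\pi(\Mh)$, and
Lemma~\ref{modular} gives
$$\nabla^{it}\, \pi(\Mh)\, \nabla^{-it} = \pi(\Mh) \; .$$

The algebra $ePe$ acts faithfully on $\cH$, and there $\mu$ is implemented by $(\io \ot \pi)(W)$. So
$1 \ot B(K_0)$ is exactly the set of elements of $ePe$ which commute with $\pi(\Mh)$. Therefore it is
invariant under the modular group of $\Psi$. The restricted group is implemented by a one-parameter
unitary group on $K_0$. Choose a unit vector $\kappa \in K_0$ which is entire analytic for this unitary
group, and let $f$ be the projection onto $\C\kappa$. Then $1 \ot f$ is entire analytic for the modular
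group. Define
$$\vfi(x) = \Psi(x \ot f) \qquad\text{and}\qquad \Lambda_\vfi(x) = \Lambda(x \ot f) \; .$$
The weight $\vfi$ is normal and faithful. For $Z \in \cN_\Psi$ we have
$$(\io \ot \om_{\kappa,\kappa})(Z) \ot f = (1 \ot f)Z(1 \ot f) \in \cN_\Psi \; ,$$
and so $\vfi$ is semifinite. By Eq.~\eqref{inv}, the closure of $\Lambda_\vfi(\cN_\vfi)$ is invariant
under $M$ and $\Mh$. So it has the form $H \ot L$, and Eq.~\eqref{gns} holds.

Finally, let $x \in \cN_\vfi$ and $\eta \in H$, and put $x_j = (\om_{\eta,e_j} \ot \io)\de(x)$. Then
$(\om_{\eta,\eta} \ot \io)\de(x^*x) = \sum_j x_j^*x_j$, so that
$$\vfi\bigl((\om_{\eta,\eta} \ot \io)\de(x^*x)\bigr) = \sum_j \|\Lambda_\vfi(x_j)\|^2 =
\|W_{12}^*(\eta \ot \Lambda_\vfi(x))\|^2 = \|\eta\|^2\, \vfi(x^*x) \; .$$
Every positive normal functional is a sum of vector functionals, so $\vfi$ is left invariant.
\end{proof}

\section{Kac systems and l.c.\ quantum groups}

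\subsection{The characterization of regular representations}

\begin{theorem}\label{main}
Let $H$ be a separable Hilbert space and $W$ a multiplicative unitary on $H \ot H$. The following
assertions are equivalent.
\begin{enumerate}
\item $W$ is well-behaved, and irreducible with respect to some self-adjoint unitary $U$.
\item $W$ is the left regular representation of a l.c.\ quantum group, in a GNS-construction on $H$ for
its left Haar weight.
\end{enumerate}
The quantum group is then given by $M = A''$ and $\de(x) = W^*(1 \ot x)W$.
\end{theorem}

\begin{proof}
Suppose that $(W,U)$ is admissible. Proposition~\ref{haar} gives a left invariant n.s.f.\ weight $\vfi$
on $(M,\de)$. The pair $(\Si V^* \Si,U)$ is admissible as well and has first leg $A$. By
Lemma~\ref{rel}.1, its comultiplication is the opposite of $\de$. So Proposition~\ref{haar} also gives a
right invariant n.s.f.\ weight, and $(M,\de)$ is a l.c.\ quantum group.

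Compare Eq.~\eqref{gns} with Eq.~\eqref{regrep}. On the GNS-space $H \ot L$, the von Neumann algebras of
this quantum group and of its dual are $M \ot 1$ and $\Mh \ot 1$. They must generate $B(H \ot L)$, so
$L$ is one-dimensional. Then Eq.~\eqref{gns} says that $W$ is the left regular representation.

The converse is known (see \cite{BV} and \cite{BS}, Section~6), and we recall the argument. The left
regular representation is well-behaved. Let $U$ be a scalar multiple of $\Jh J$ with $U^2 = 1$. Then
$N = M'$, $\Nh = \Mh'$, and $V = (\Jh \ot \Jh)\Wh(\Jh \ot \Jh)$ is multiplicative. So Lemma~\ref{rel}.1
holds. Together with $Y \in \Mh \ot M'$ and $V \in \Mh' \ot M$, it shows that $YWV$ conjugates $x \ot 1$
to $1 \ot x$ for $x \in M$ and for $x \in \Mh$, hence for all $x \in B(H)$. So does $F$. Therefore
$F^*YWV = 1 \ot z$ for some unitary $z$, and
$$(FW)^3 = F^*(1 \ot z)F = z \ot 1 \; .$$
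This operator commutes with $FW$, which means that $W(z \ot 1)W^* = 1 \ot UzU$. Hence $z \in M$ and
$UzU \in \Mh$. So $z \in M \cap \Mh' = \C$.
\end{proof}

\subsection{Kac systems}

Recall that $W$ is called \emph{regular} if $[\cC(W)] = \cK$. In a Kac system $(H,W,U)$, the unitary $W$
is regular and irreducible with respect to $U$; see \cite{BS}, Section~6.

\begin{corollary}\label{kac}
Every regular irreducible multiplicative unitary, and in particular the multiplicative unitary of every
Kac system, is the left regular representation of a l.c.\ quantum group. So both of its legs carry left
and right Haar weights, it is manageable, and its antipode has a polar decomposition $S = R\tau_{-i/2}$.
\end{corollary}

\begin{proof}
A regular multiplicative unitary is well-behaved by \cite{BS}, Propositions~3.5 and 3.6. So
Theorem~\ref{main} applies. The remaining statements hold for every l.c.\ quantum group \cite{KV1,KV2}.
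\end{proof}

In particular, the Kac systems which enter the bicrossed product and double constructions of \cite{BS},
Section~8, and those which result from them, are l.c.\ quantum groups. They belong to the framework in
which the extension theory of \cite{VV} is developed.

\begin{remark}
The unitary $U$ is used in an essential way. It provides the factorization \eqref{factor} and the
operations of Lemma~\ref{ops}.3 and \ref{ops}.4, which make the algebra $\cA$ stable under
$\Phi \mapsto \Phi^\sharp$. We do not prove that a regular multiplicative unitary has Haar weights when
no such $U$ is given. We also do not know whether an irreducible multiplicative unitary is automatically
well-behaved.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Baaj} S.~Baaj, Repr\'esentation r\'eguli\`ere du groupe quantique des d\'eplacements de
Woronowicz. \emph{Ast\'erisque} \textbf{232} (1995), 11--48.

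\bibitem{BS} S.~Baaj and G.~Skandalis, Unitaires multiplicatifs et dualit\'e pour les produits crois\'es
de $C^*$-alg\`ebres. \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{26} (1993), 425--488.

\bibitem{BSV} S.~Baaj, G.~Skandalis and S.~Vaes, Non-semi-regular quantum groups coming from number
theory. \emph{Comm. Math. Phys.} \textbf{235} (2003), 139--167.

\bibitem{BV} S.~Baaj and S.~Vaes, Double crossed products of locally compact quantum groups.
\emph{J. Inst. Math. Jussieu} \textbf{4} (2005), 135--173.

\bibitem{DJM} K.~De Commer, G.~Janssens and W.~Malfait, Haar measure for totally positive split real
semisimple quantum groups of classical type. Preprint, arXiv:2610.13213.

\bibitem{KV1} J.~Kustermans and S.~Vaes, Locally compact quantum groups. \emph{Ann. Sci. \'Ecole Norm.
Sup.} \textbf{33} (2000), 837--934.

\bibitem{KV2} J.~Kustermans and S.~Vaes, Locally compact quantum groups in the von Neumann algebraic
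setting. \emph{Math. Scand.} \textbf{92} (2003), 68--92.

\bibitem{Lax} P.D.~Lax, Symmetrizable linear transformations. \emph{Comm. Pure Appl. Math.} \textbf{7}
(1954), 633--647.

\bibitem{Lom} V.I.~Lomonosov, Invariant subspaces for the family of operators which commute with a
completely continuous operator. \emph{Funct. Anal. Appl.} \textbf{7} (1973), 213--214.

\bibitem{MRW} R.~Meyer, S.~Roy and S.L.~Woronowicz, Homomorphisms of quantum groups. \emph{M\"unster J.
Math.} \textbf{5} (2012), 1--24.

\bibitem{Stra} \c{S}.~Str\u{a}til\u{a}, \emph{Modular Theory in Operator Algebras}. Abacus Press,
Tunbridge Wells, 1981.

\bibitem{Tim} T.~Timmermann, \emph{An Invitation to Quantum Groups and Duality}. European Mathematical
Society, Z\"urich, 2008.

\bibitem{VV} S.~Vaes and L.~Vainerman, Extensions of locally compact quantum groups and the bicrossed
product construction. \emph{Adv. Math.} \textbf{175} (2003), 1--101.

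\bibitem{VD1} A.~Van Daele, The Haar measure on some locally compact quantum groups. Preprint,
arXiv:math/0109004.

\bibitem{VD2} A.~Van Daele, From Hopf algebras to topological quantum groups. A short history, various
aspects and some problems. Preprint, arXiv:1901.04328.

\bibitem{Wor1} S.L.~Woronowicz, From multiplicative unitaries to quantum groups. \emph{Internat. J.
Math.} \textbf{7} (1996), 127--149.

\bibitem{Wor2} S.L.~Woronowicz, Haar weight on some quantum groups. In \emph{Group 24: Physical and
Mathematical Aspects of Symmetries}, Institute of Physics Conference Series \textbf{173}, 2003.

\end{thebibliography}

\end{document}
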